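\documentclass[a4paper,12pt,leqno]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rem}{Remark}
\newtheorem*{thrm}{Theorem}
\newcommand{\Ekt}{\mathbb{E}(\kappa,\tau)}
\newcommand{\Ss}{\mathbb{S}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ddiv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\pf}{\noindent{\it Proof:} }
\newcommand{\pfend}{\hfill$\square$\medskip}

\title{An Alexandrov theorem in Berger spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
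We prove that, in every Berger sphere sufficiently close to the round one, a compact embedded surface of constant mean curvature contained in an open hemisphere is a rotational sphere. There is no restriction on the genus or on the value of the mean curvature. This establishes a conjecture of Fern\'andez and Mira for an open set of the homogeneous manifolds $\Ekt$, and answers a question of Liu and Ma. For small mean curvature, the conclusion holds in all Berger spheres with $\kappa<8\tau^2$. The proof combines a Minkowski formula for Berger metrics with an obstacle problem which cuts the small necks of the surface.
\end{abstract}

\noindent{\it keywords:} Constant Mean Curvature, Alexandrov Theorem, Homogeneous Manifolds, Berger Spheres, Minkowski Formula.\\[2mm]
{\it subjclass:} 53A10, 53C30, 53C42, 49Q20.

\section{Introduction}

By Alexandrov's theorem \cite{Al}, a compact embedded surface of constant mean curvature in $\R^3$, in $\mathbb H^3$ or in an open hemisphere of $\Ss^3$ is a round sphere. Besides the original proof by reflection, there are proofs by integral formulas (\cite{MR,Br}) and by spinors (\cite{HMZ}). An analogous theorem in the homogeneous $3$-manifolds $\Ekt$ with $4$-dimensional isometry group was one of the stated motivations for Roth's spinorial description of their surfaces \cite{Ro}.

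For $\tau=0$, the reflection method applies (\cite{HH}). For $\tau\neq0$ and $\kappa\neq4\tau^2$, there are no reflections. Fern\'andez and Mira \cite[Section 4.5]{FM} conjectured that the rotational spheres are nevertheless the only compact embedded surfaces of constant mean curvature in $Nil_3$, in $\widetilde{PSL_2(\R)}$ and in hemispheres of Berger spheres. Recently, Liu and Ma \cite{LM} disproved this in the Berger spheres with $\kappa>8\tau^2$, by constructing rotational tori. They asked whether every non-round Berger sphere contains a counterexample. To our knowledge, the conjecture had not been proved in any $\Ekt$ with $\tau\neq0$ and $\kappa\neq4\tau^2$.

In this paper, we prove the conjecture in all Berger spheres for which $\kappa/4\tau^2$ is close enough to $1$ (Theorem \ref{thm1}). So the question of Liu and Ma has a negative answer. In the whole range $\kappa<8\tau^2$, we prove the conjecture for small mean curvature (Theorem \ref{thm2}). We also show that the construction of \cite{LM} yields no torus when $\kappa\leq8\tau^2$ (Theorem \ref{thm3}).

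Theorem \ref{thm1} does not follow from the round case by a limit argument. The genus, the area and the mean curvature are unbounded, and the surface may approach the equator. Moreover, a surface of almost constant mean curvature can be a chain of spheres joined by tiny necks (see \cite{CM}). On such a chain the Heintze--Karcher inequality is almost an equality, so it cannot absorb the error due to the change of metric.

We proceed as follows. We first find a weighted Minkowski formula for Berger metrics. Around each inscribed ball of almost maximal radius, we then isolate an almost round piece of the enclosed domain by solving an obstacle problem. These pieces satisfy an exact inequality, with no error term. On the rest of the domain, the Heintze--Karcher argument has enough room for the error. The sum of the two estimates contradicts the Minkowski formula, unless the surface is a sphere. No spinors are used. The closeness required in Theorem \ref{thm1} is not explicit, and we do not settle the conjecture in $Nil_3$ or $\widetilde{PSL_2(\R)}$.

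\section{Preliminaries}

\subsection{Berger spheres and their surfaces}

Let $g_0=\langle\cdot,\cdot\rangle$ be the round metric of the unit sphere $\Ss^3\subset\mathbb C^2$, and let $V(x)=ix$ be the Hopf field. Up to a homothety we take $\kappa=4$ and $\tau>0$. The Berger sphere $\Ekt$ is then $\Ss^3$ with the metric $g=g_0+(\tau^2-1)\langle V,\cdot\rangle^2$. Its dual metric is
$$g^{-1}=g_0^{-1}+\eps\,V\otimes V,\qquad \eps=\frac{\kappa}{4\tau^2}-1>-1 .$$
Thus $\kappa<8\tau^2$ means $\eps<1$. The group $U(2)$ acts by isometries of both metrics. An \emph{open hemisphere} is a set
$$\Ss^3_+=\{f>0\},\qquad f(x)=\langle x,e\rangle,\quad |e|=1,$$
as in \cite{LM}. Since $U(2)$ is transitive, we may fix $e$.

\emph{Mean curvatures always refer to $g$. Unless they carry the index $g$, all other objects refer to $g_0$}: the connection $\nabla$, balls, normals, and the measures $dA$ and $dv$. The volume element of $g$ is $\tau\,dv$, so both metrics have the same divergence.

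Let $E$ be a domain with outer unit normal $N$ and shape operator $A=\nabla N$. We set
$$\nu=\langle N,V\rangle,\qquad T=V-\nu N,\qquad F=\sqrt{1+\eps\nu^2}.$$
The outer $g$-unit normal is $n=(N+\eps\nu V)/F$, and $dA_g=\tau F\,dA$. We denote the mean curvature of $\partial E$ by $H_E=\frac12\ddiv n$.

\begin{lem}\label{lemH}
We have $2H_E=\tr(MA)$, where $M=F^{-1}\mathrm{Id}+\eps F^{-3}\,T\otimes T$. The endomorphism $M$ of $T\partial E$ is symmetric, with positive eigenvalues $F^{-1}$ and $(1+\eps)F^{-3}$.
\end{lem}

\pf Extend $N$ so that $\nabla_NN=0$. The field $V$ is Killing and $\nabla_VV=0$. Hence $\ddiv V=0$, $d\nu(N)=0$ and $d\nu(V)=\langle AT,T\rangle$. It follows that
$$\ddiv n=\frac{\tr A+\eps\langle AT,T\rangle}{F}-\frac{\eps^2\nu^2\langle AT,T\rangle}{F^3}=\frac{\tr A}{F}+\frac{\eps\langle AT,T\rangle}{F^3}.$$
The eigenvalues are obtained from $|T|^2=1-\nu^2$.\pfend

We will conclude by means of the following classification.

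\begin{thrm}[Abresch--Rosenberg \cite{AR}]
An immersed sphere of constant mean curvature in $\Ekt$ is rotational.
\end{thrm}

\subsection{Two regularity results}

We use two standard facts on sets of finite perimeter in Riemannian $3$-manifolds. The first is the regularity of almost minimizers (\cite{Ta}, \cite[Part III]{Ma}). The second is a consequence of Allard's theorem \cite{All}.

\begin{enumerate}[(R1)]
\item Assume that, for some constant $K$ and all sets $E'$,
$$\Area_g(\partial E)\leq\Area_g(\partial E')+K\Vol_g(E\triangle E').$$
Then, up to a null set, $E$ is an open set whose boundary is an embedded surface with bounded mean curvature, of class $W^{2,p}$ for all $p<\infty$.
\item Let $E_j$ be domains with $W^{2,p}$ boundary, $p>2$, contained in a fixed compact set, and let $g_j$ be smoothly converging metrics. Assume that the mean curvatures of $\partial E_j$ are uniformly bounded, that $E_j$ converges in $L^1$ to a smooth domain $E$, and that the perimeters converge to that of $E$. Then for large $j$, $\partial E_j$ is a graph over $\partial E$, and the graph functions tend to $0$ in $C^{1,1/2}$.
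\end{enumerate}

\section{Integral formulas in a hemisphere}

\subsection{A special vector field}

We set $h=df(V)$ and
$$X=-\nabla f+\eps hV .$$

\begin{prop}\label{propX}
The field $X$ satisfies
$$\cL_Xg^{-1}=-2f\big(g_0^{-1}-\eps^2\,V\otimes V\big),\qquad \ddiv X=(3-\eps)f .$$
\end{prop}

\pf We have $\nabla^2f=-fg_0$, $dh(V)=-f$ and $[V,\nabla f]=\nabla h$. With $S=\nabla h\otimes V+V\otimes\nabla h$, this gives
\begin{align*}
\cL_{-\nabla f}\,g_0^{-1}&=-2fg_0^{-1},&\cL_{-\nabla f}(V\otimes V)&=S,\\
\cL_{hV}\,g_0^{-1}&=-S,&\cL_{hV}(V\otimes V)&=2f\,V\otimes V .
\end{align*}
The terms in $S$ cancel in $\cL_Xg^{-1}$. Finally, $\ddiv X=3f+\eps\,dh(V)$.\pfend

\begin{rem}
The flow of $X$ is length non-decreasing for $g$ in $\Ss^3_+$ exactly when $\eps\leq1$, that is, $\kappa\leq8\tau^2$. This is the complement of the range of \cite{LM}.
\end{rem}

\subsection{The Minkowski formula}

Fix a real number $H$. For a vector field $Z$ and a domain $E$ with $W^{2,p}$ boundary, we set
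$$\cD_Z(E)=\int_{\partial E}\Phi_Z\,dA-2H\int_E\ddiv Z\,dv,\qquad \Phi_Z=F\ddiv Z+\frac{(\cL_Zg^{-1})(N,N)}{2F},$$
where $N$ is identified with a $1$-form by $g_0$. The function $\Phi_Z/F$ is the tangential divergence of $Z$ for $g$. So $\tau\cD_Z(E)$ is the first variation of $\Area_g-2H\Vol_g$ along $Z$. Since $g(Z,n)\,dA_g=\tau\langle Z,N\rangle\,dA$, we get
\begin{equation}\label{firstvar}
\cD_Z(E)=\int_{\partial E}2(H_E-H)\langle Z,N\rangle\,dA .
\end{equation}
We write $\cD=\cD_X$. By Proposition \ref{propX},
\begin{equation}\label{defD}
\cD(E)=\int_{\partial E}fw\,dA-\gamma\int_Ef\,dv,
\end{equation}
where
$$\gamma=2H(3-\eps),\qquad w=F\Big(2-\eps+\eps\,\frac{(1+\eps)\nu^2}{F^2}\Big).$$
The quotient $w/F$ lies between $2-\eps$ and $2$. In particular, $w>0$ when $\eps<1$.

Now let $\Sigma\subset\Ss^3_+$ be a compact connected embedded surface, without boundary, of constant mean curvature. It bounds a domain $\Omega$ with $\overline\Omega\subset\Ss^3_+$, and we take $H=H_\Omega$. From (\ref{firstvar}) and (\ref{defD}), we obtain the following.

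\begin{prop}[Minkowski formula]\label{mink}
We have $\int_\Sigma fw\,dA=\gamma\int_\Omega f\,dv$. In particular, $H>0$ if $\eps<1$.
\end{prop}

The corresponding formula in $Nil_3$ comes from the Heisenberg dilations. It is used by Espinar and Mira \cite{EM} to solve the isoperimetric problem in that space.

\subsection{Inscribed balls}

An \emph{inscribed ball} is an open ball $D\subset\Omega$ whose boundary touches $\Sigma$. Its radius $t$ is less than $\pi/2$, so it is convex. At a point of contact we have $A\leq\cot t\,\mathrm{Id}$, and Lemma \ref{lemH} gives
\begin{equation}\label{maxrad}
2H\tan t\leq\tr M .
\end{equation}

The next lemma is a local form of the Heintze--Karcher argument of Montiel and Ros \cite{MR}. We use Brendle's version \cite{Br}, based on the hyperbolic metric $f^{-2}g_0$, and write it in the Klein model.

\begin{lem}\label{HK}
Assume $H>0$. To each $y\in\Omega$ one can associate an inscribed ball $D_y$ containing $y$ and a point $p_y\in\partial D_y\cap\Sigma$, with the following property. Let $R\subset\Omega$ and $\Sigma'\subset\Sigma$ be Borel sets and let $s_*>0$. Assume that, for all $y\in R$, we have $p_y\in\Sigma'$ and the radius of $D_y$ is at most $\arctan s_*$. Then
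$$\int_Rf\,dv\leq\int_{\Sigma'}f\int_0^{s_*}\frac{(\tr M-2Hs)_+^2}{4\det M}\,ds\,dA .$$
\end{lem}

\pf Let $\pi$ be the orthogonal projection of $\R^4$ onto $e^\perp$. It is injective on $\Ss^3_+$, with Jacobian $f$. For $y\in\Omega$, let $m$ be the minimum over $x\in\Sigma$ of
$$\frac{1-\langle x,\pi y\rangle}{f(x)}=f(y)+\frac{1-\langle x,y\rangle}{f(x)},$$
and let $p=p_y$ be a point where it is attained. Then $m>f(y)$. The vector $z=\pi y+me$ satisfies $\langle x,z\rangle\leq1$ on $\Sigma$, with equality at $p$, and $\langle y,z\rangle>1$. So the ball $D_y=\{x\in\Ss^3:\langle x,z\rangle>1\}$ contains $y$, misses $\Sigma$ and touches it at $p$. Therefore it is inscribed, and $z=p-sN(p)$, where $s>0$ is the tangent of its radius. Moreover, $\mathrm{Id}-sA\geq0$ at $p$.

Thus $\pi(R)$ is covered by the map $(p,s)\mapsto\pi(p-sN(p))$, restricted to the pairs with $p\in\Sigma'$, $0<s\leq s_*$ and $\mathrm{Id}-sA\geq0$. Its Jacobian is $f(p)\det(\mathrm{Id}-sA)$. For these pairs, $\tr M-2Hs=\tr(M(\mathrm{Id}-sA))\geq0$, and the arithmetic-geometric mean inequality gives
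$$4\det M\,\det(\mathrm{Id}-sA)\leq(\tr M-2Hs)^2 .$$
We conclude by the area formula.\pfend

\section{Embedded surfaces of constant mean curvature}

\subsection{The results}

All surfaces below are connected and without boundary.

\begin{thm}\label{thm1}
There exists $\delta>0$ with the following property. Let $\Ekt$ be a Berger sphere with $\big|\frac{\kappa}{4\tau^2}-1\big|<\delta$. Then every compact embedded surface of constant mean curvature contained in an open hemisphere of $\Ekt$ is a rotational sphere.
\end{thm}

\begin{thm}\label{thm2}
Let $\Ekt$ be a Berger sphere with $\kappa<8\tau^2$. There exists $H_0>0$ such that every compact embedded surface of constant mean curvature $H$, with $|H|\leq H_0$, contained in an open hemisphere of $\Ekt$ is a rotational sphere.
\end{thm}

\subsection{Large balls}

We prove both theorems at once, by contradiction. If one of them fails, the Abresch--Rosenberg theorem gives parameters $\eps_j$ and embedded surfaces $\Sigma_j=\partial\Omega_j\subset\Ss^3_+$ of \emph{positive genus}, with constant mean curvatures $H_j>0$. After passing to a subsequence, we are in one of the following cases.

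\begin{enumerate}[\quad]
\item \emph{Case I:} $\eps_j\to0$ and $H_j\to H_\infty\in(0,\infty]$.
\item \emph{Case II:} $\eps_j\to\eps_\infty\in(-1,1)$ and $H_j\to0$.
\end{enumerate}

In Case I, we choose positive numbers $\eta_j\to0$ with $\eps_j=o(\eta_j^3)$. From now on we omit the index $j$, and we set
$$r=\arctan\frac1H,\qquad s_*=\begin{cases}(1-\eta)/H&\text{in Case I,}\\ H^{-1/2}&\text{in Case II.}\end{cases}$$
Note that $rH\leq1$.

\begin{defn}
An inscribed ball is called \emph{large} if its radius exceeds $\arctan s_*$.
\end{defn}

All statements below hold for $j$ large enough. They are uniform with respect to the choice of the balls, because the proofs apply to arbitrary sequences of balls. The letter $C$ denotes constants independent of $j$ and of the balls.

By (\ref{maxrad}) in Case I, and trivially in Case II, every inscribed ball has radius at most $(1+o(1))r$. Hence a large ball has radius $(1+o(1))r$. Since it lies in $\Ss^3_+$, its center $c$ satisfies $f(c)\geq\sin((1+o(1))r)$. Therefore
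\begin{equation}\label{weight}
r\leq Cf(c),\qquad |f|\leq Cf(c)\quad\text{on }B(c,3r/2).
\end{equation}
In Case II, we have moreover $c\to e$ and $\Omega\subset B(c,(1+o(1))r)$.

We describe domains near a large ball as radial graphs. Identify the unit sphere of $T_c\Ss^3$ with $\Ss^2$ by means of the element of $SU(2)$ sending $c$ to a fixed point. For a function $v$ on $\Ss^2$ with $|v|\leq1/2$, set
$$U_v=\{\exp_c(\rho\omega):\ \omega\in\Ss^2,\ 0\leq\rho<r(1+v(\omega))\}.$$
In the coordinates $\rho\omega/r$, the metrics $r^{-2}g$ do not depend on $c$, and they converge smoothly as $j\to\infty$. We can write
$$\frac{1}{\tau r^2}\big(\Area_g(\partial U_v)-2H\Vol_g(U_v)\big)=\int_{\Ss^2}L(\omega,v,\nabla v)\,d\omega,$$
where the Lagrangians $L$ also converge smoothly. The Euler--Lagrange operator of $L$ is the divergence form elliptic operator
\begin{equation}\label{EL}
\cE(v)=2r\,(H_{U_v}-H)\,\frac{\sin^2(r(1+v))}{r^2}.
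\end{equation}
In Case I, the limit metric is round or Euclidean. The limit operator $\cE_\infty$ then satisfies
\begin{equation}\label{lin}
\cE_\infty(0)=0,\qquad D\cE_\infty(0)=-(\Delta_{\Ss^2}+2).
\end{equation}

\subsection{Cutting the necks}

The obstacle problem used here is of a classical type; see for instance \cite{SZ}.

\begin{prop}\label{cut}
Fix $\Lambda>1$. There is $\sigma\in(0,1/4)$, independent of $j$, such that every large ball $B$ is contained in a domain $U\subset\Omega$ with the following properties.
\begin{enumerate}[i)]
\item $U=U_v$, where $v\in W^{2,p}$ for all $p<\infty$ and $\|v\|_{C^1}=o(1)$.
\item $H_U=H$ a.e. on $\partial U\cap\Sigma$, and $H_U\geq\Lambda/r$ a.e. on $\Gamma=\partial U\setminus\Sigma$.
\end{enumerate}
\end{prop}

\pf Let $c$ be the center of $B$. For $\sigma\in(0,1/4)$, set $B'=B(c,(1+\sigma)r)$. Let $U$ minimize
$$\Area_g(\partial E)-\frac{2\Lambda}{r}\Vol_g(E)\quad\text{among the sets with}\quad B\subset E\subset\Omega\cap B' .$$
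A minimizer exists by compactness in $BV$.

\smallskip
\emph{Step 1: regularity.} Let $G$ be a smooth domain. Extend its outer $g$-normal to a smooth field of $g$-length at most $1$. The divergence theorem for this field on $E\setminus G$ gives
$$\Area_g(\partial(E\cap G))\leq\Area_g(\partial E)+K_G\Vol_g(E\setminus G)$$
for every $E$. We apply this to $\Omega$, to $B'$ and, on complements, to $B$. Comparing $U$ with $(E\cap\Omega\cap B')\cup B$, we see that $U$ satisfies the hypothesis of (R1), with a constant which may depend on $j$.

Two $W^{2,p}$ graphs have the same second derivatives a.e. where they coincide. So, a.e. on its contact set with $\Sigma$, $\partial B$ or $\partial B'$, the surface $\partial U$ has the mean curvature of that obstacle; the orientations agree because of the inclusions. Away from the obstacles, $H_U=\Lambda/r$. Hence
\begin{equation}\label{Hbound}
|H_U|\leq C\Lambda/r,
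\end{equation}
with $C$ independent of $\sigma$. Outward variations supported in $\Omega\cap B'$ are admissible, so $H_U\geq\Lambda/r$ a.e. on $\partial U\cap\Omega\cap B'$. In particular, $H_U\geq H$ a.e. on $\partial U\cap B'$. Thus $ii)$ will follow from $i)$, which implies $\partial U\subset B'$.

\smallskip
\emph{Step 2: $\partial U$ is a graph.} Suppose that $U\subset B(c,(1+o(1))r)$ along a subsequence. Comparison with $B$ gives
$$\Area_g(\partial U)\leq\Area_g(\partial B)+o(r^2).$$
After rescaling by $1/r$, the sets $U$ converge to the unit coordinate ball. Their perimeters converge as well, by lower semicontinuity. By (\ref{Hbound}) and (R2), $U=U_v$ with $v\to0$ in $C^{1,1/2}$.

In Case II the assumption always holds, so the proof is complete, with $\sigma=1/8$. In Case I, we deduce that there is a fixed $\sigma>0$ for which $U=U_v$ with $\|v\|_{C^{1,1/2}}\leq1/2$, for all large $j$. Otherwise, this would fail along a subsequence with $\sigma_j\to0$, contrary to what we just proved.

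\smallskip
\emph{Step 3: the graphs converge to $0$ in Case I.} Let $v_\infty$ be the $C^1$ limit of a subsequence of the functions $v$. Since $B\subset U$, we have $v_\infty\geq0$. A point of $\partial B\cap\Sigma$ belongs to $\partial U$, so $v_\infty$ vanishes somewhere. By Step 1 and (\ref{EL}), we have
$$\cE_\infty(v_\infty)-\cE_\infty(0)\geq0\quad\text{weakly on }\{v_\infty<\sigma\}.$$
The left-hand side is a linear uniformly elliptic operator in divergence form, with bounded coefficients, applied to $v_\infty$. By the weak Harnack inequality \cite[Theorem 8.18]{GT}, the zero set of $v_\infty$ is open. Hence $v_\infty=0$, which proves $i)$.\pfend

We call $U$ the \emph{piece} associated with $B$. If $\Gamma$ were empty, the connected surface $\Sigma$ would be the sphere $\partial U$. So $\Gamma$ is a nonempty open subset of $\partial U$, and its area $|\Gamma|$ is positive.

\subsection{The Minkowski functional of a piece}

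The key estimate is the following. It has no additive error, so it can be used however small the necks are.

\begin{prop}\label{defect}
There is $c_0>0$, independent of $j$ and $\Lambda$, such that every piece satisfies
$$\cD(U)\geq c_0\,rf(c)\int_{\partial U}(H_U-H)\,dA .$$
\end{prop}

Recall that $H_U-H\geq0$ a.e. We treat the two cases separately.

\subsubsection{Case II}

On the equator $\{f=0\}$, the outer normal of $\Ss^3_+$ is $N=-e$, and $|h|\leq1$. Hence
$$\langle X,N\rangle=1-\eps h^2\geq\min(1,1-\eps).$$
The surface $\partial U$ converges in $C^1$ to the equator, and $\eps_\infty<1$. So $\langle X,N\rangle$ has a positive lower bound on $\partial U$ which depends only on $\eps_\infty$. Since $rf(c)\leq\pi/2$, the proposition follows from (\ref{firstvar}).\pfend

\subsubsection{Case I}

For small pieces near the equator, the sign of $\langle X,N\rangle$ cannot be controlled in this way, even after adding a Killing field of $g$ to $X$. We first compare $\partial U$ with a surface of constant mean curvature, obtained by a Lyapunov--Schmidt reduction as in \cite{Ye}.

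\begin{lem}\label{sphere}
Let $U=U_v$ be a piece. There is a function $u$ with $\|u\|_{C^2}=o(1)$ such that $\partial U_u$ has constant mean curvature $H$ and
$$\|v-u\|_{W^{1,1}(\Ss^2)}\leq\frac Cr\int_{\partial U}(H_U-H)\,dA .$$
\end{lem}

\pf Let $\cK$ be the kernel of $\Delta_{\Ss^2}+2$, which consists of the linear functions, and let $\Pi$ be the $L^2$ projection onto $\cK$. Consider the maps $u\mapsto(\Pi u,(\mathrm{Id}-\Pi)\cE(u))$, from a neighborhood of $0$ in $C^{2,1/2}$ to $\cK\times(C^{0,1/2}\cap\cK^\perp)$. They converge in $C^1$, and by (\ref{lin}) their limit vanishes at $0$ and has an invertible derivative there. Since $\Pi v\to0$, the inverse function theorem gives functions $u\to0$ in $C^{2,1/2}$ with
$$\Pi u=\Pi v,\qquad\cE(u)\in\cK .$$

Let $Y\in\mathfrak{su}(2)$. It is a Killing field of $g$, so $\cD_Y(U_u)=0$. By (\ref{firstvar}) and (\ref{EL}), this reads
$$\int_{\Ss^2}\cE(u)\,\frac{\langle Y,N\rangle}{\langle\partial_\rho,N\rangle}\,d\omega=0 .$$
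On any round sphere centered at $c$, the normal component of a Killing field $Y$ of $g_0$ is $\langle Y(c),\omega\rangle$. So the quotient above equals $\langle Y(c),\omega\rangle+o(|Y(c)|)$, uniformly in $\omega$. The vector $Y(c)$ is arbitrary and $\cE(u)\in\cK$. Therefore $\cE(u)=0$.

Set $\psi=v-u$, which is orthogonal to $\cK$. As $u$ and $v$ tend to $0$ in $C^1$, we have
$$\cE(v)=\cE(v)-\cE(u)=-(\Delta_{\Ss^2}+2)\psi+P\psi,$$
where $P$ is a linear second order operator in divergence form whose coefficients tend uniformly to $0$. In particular, $\|P\psi\|_{W^{-1,3/2}}=o(1)\|\psi\|_{W^{1,3/2}}$. On the other hand,
$$\|\psi\|_{W^{1,3/2}}\leq C\|(\Delta_{\Ss^2}+2)\psi\|_{W^{-1,3/2}} .$$
Finally, $L^1$ embeds in $W^{-1,3/2}$, because $W^{1,3}(\Ss^2)\subset L^\infty$. We get $\|\psi\|_{W^{1,3/2}}\leq C\|\cE(v)\|_{L^1}$, and (\ref{EL}) gives the result.\pfend

We now prove Proposition \ref{defect} in Case I. Let $Y_0$ be the Killing field of $g_0$ with $Y_0(c)=-\cos r\,\nabla f(c)$ and $\nabla Y_0(c)=0$, and set
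$$Z=-\nabla f-Y_0 .$$
We have $|Z(c)|\leq r^2$ and $\nabla Z=f\,\mathrm{Id}-\nabla Y_0$. Also $|\nabla Y_0|\leq Cr$ and $|\nabla^2Z|\leq C$ on $B(c,3r/2)$. By (\ref{weight}), on this ball,
\begin{equation}\label{Zbound}
|Z|+r|\nabla Z|+r^2|\nabla^2Z|\leq Crf(c).
\end{equation}
On $\partial B(c,r)$, the normal is $N=-\sin r\,c+\cos r\,\omega$, so
$$\langle Z,N\rangle=-\langle e,N\rangle-\langle Y_0(c),\omega\rangle=f(c)\sin r\geq\tfrac2\pi\,rf(c).$$
By (\ref{Zbound}) and Proposition \ref{cut}, we have $\langle Z,N\rangle\geq\big(\frac2\pi-o(1)\big)rf(c)$ on $\partial U$. Hence (\ref{firstvar}) gives
\begin{equation}\label{main}
\cD_Z(U)\geq\Big(\frac4\pi-o(1)\Big)\,rf(c)\int_{\partial U}(H_U-H)\,dA .
\end{equation}

It remains to estimate $\cD-\cD_Z$. Since $\cL_Zg_0^{-1}=-2fg_0^{-1}$ and $\ddiv Z=3f$, we have $\ddiv X-\ddiv Z=-\eps f$ and
$$\Phi_X-\Phi_Z=\eps\Big(-fF+\frac{\eps\nu^2f-\nu\langle[Z,V],N\rangle}{F}\Big).$$
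View the right-hand side as a function $\Psi(x,N)$ on the unit tangent bundle of $B(c,3r/2)$. By (\ref{weight}) and (\ref{Zbound}),
$$|\Psi|+|\partial_N\Psi|+r|\partial_x\Psi|\leq C|\eps|f(c).$$
Together with $rH\leq1$, this implies
$$\big|(\cD-\cD_Z)(U_v)-(\cD-\cD_Z)(U_u)\big|\leq C|\eps|\,r^2f(c)\,\|v-u\|_{W^{1,1}},$$
where $u$ is given by Lemma \ref{sphere}. Both $\cD$ and $\cD_Z$ vanish on $U_u$, by (\ref{firstvar}). Therefore
$$|\cD(U)-\cD_Z(U)|\leq C|\eps|\,rf(c)\int_{\partial U}(H_U-H)\,dA .$$
Since $\eps\to0$, this and (\ref{main}) prove the proposition with $c_0=1$.\pfend

\subsection{Enlarged pieces}

For a piece $U$ with center $c$, let $\widehat U$ be the union of $U$ and of all points $y\in\Omega\cap B(c,(1+\sigma)r)$ such that the geodesic segment $[c,y]$ meets $\Gamma$.

\begin{prop}\label{piece}
If $\Lambda$ is chosen large enough, independently of $j$, then every piece satisfies
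$$\gamma\int_{\widehat U}f\,dv<\int_{\partial U\cap\Sigma}fw\,dA .$$
\end{prop}

\pf The volume of $\widehat U\setminus U$ is at most $Cr|\Gamma|$. By (\ref{weight}) and $rH\leq1$,
$$\int_\Gamma fw\,dA+\gamma\int_{\widehat U\setminus U}f\,dv\leq C_0f(c)|\Gamma|,$$
with $C_0$ independent of $\Lambda$ and $\sigma$. On the other hand, Propositions \ref{cut} and \ref{defect} give $\cD(U)\geq c_0(\Lambda-1)f(c)|\Gamma|$. We choose $\Lambda$ with $c_0(\Lambda-1)>C_0$. The result follows from (\ref{defD}) and $|\Gamma|>0$.\pfend

We fix such a $\Lambda$, and the corresponding $\sigma$.

\begin{lem}\label{absorb}
Let $U$ be a piece with center $c$, and let $D$ be an inscribed ball. Then $D\subset\widehat U$ in each of the following situations:
\begin{enumerate}[i)]
\item $D$ is large and its center is at distance at most $\sigma r/2$ from $c$;
\item $\partial D$ touches $\Sigma$ at a point of $\partial U$.
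\end{enumerate}
\end{lem}

\pf Let $y\in D\setminus U$. It suffices to show that $y\in B(c,(1+\sigma)r)$ and that $[c,y]$ contains a point $y_1\in D\cap U$. Indeed, the segment $[y_1,y]$ then lies in the convex set $D\subset\Omega$. So it meets $\partial U$ at a point of $\Omega$, that is, at a point of $\Gamma$.

In situation $i)$, we have $c\in D\subset B(c,(1+\sigma)r)$, and we take $y_1=c$.

In situation $ii)$, let $t$ be the radius of $D$ and $p$ the point of contact. We take for $y_1$ the point of $[c,y]$ at distance $t/2$ from $y$. Suppose that one of the two required properties fails along a subsequence, and rescale $g_0$ by $t^{-2}$ around $p$. Recall that $t\leq(1+o(1))r$ and $\|v\|_{C^1}\to0$. So, along a further subsequence, $U$ converges locally in $C^1$ to a geodesic ball $U_\infty$ of radius at least $1$, or to a Euclidean half-space. The geodesics issued from $c$ converge to geodesics normal to $\partial U_\infty$.

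The balls $D$ converge to a unit ball $D_\infty$ with the same outer normal as $U_\infty$ at $p$. Hence $D_\infty\subset U_\infty$. The limit of $y$ is then a common boundary point of $D_\infty$ and $U_\infty$. In particular, $y$ is at distance $o(t)$ from $U$, so $y\in B(c,(1+\sigma)r)$. The limit of $y_1$ lies on the common inner normal, at distance $1/2$ from the limit of $y$. It belongs to the open set $D_\infty\subset U_\infty$, so $y_1\in D\cap U$ for large $j$. This is a contradiction.\pfend

\subsection{Proof of Theorems \ref{thm1} and \ref{thm2}}

Choose a maximal family of large balls whose centers $c_1,\dots,c_k$ are at mutual distances greater than $\sigma r/2$. This family is finite, and it may be empty. Let $U_1,\dots,U_k$ be the associated pieces.

The sets $\partial U_i\cap\Sigma$ are pairwise disjoint. Indeed, at a point $p$ of such a set, $U_i$ and $\Omega$ have the same outer normal. So $c_i$ is at distance $o(r)$ from $\exp_p(-rN(p))$, by Proposition \ref{cut}. This cannot hold for two different indices.

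Now set
$$R=\Omega\setminus\bigcup_i\widehat U_i,\qquad\Sigma'=\Sigma\setminus\bigcup_i\partial U_i .$$
Let $y\in R$. By Lemma \ref{absorb} and the maximality of the family, the ball $D_y$ is not large and $p_y\in\Sigma'$. So Lemma \ref{HK} gives
\begin{equation}\label{rest}
\gamma\int_Rf\,dv\leq\int_{\Sigma'}fq\,dA,\qquad q=\gamma\int_0^{s_*}\frac{(\tr M-2Hs)_+^2}{4\det M}\,ds .
\end{equation}

We claim that $q<w$ everywhere. In Case I, we have $M=\mathrm{Id}+O(\eps)$ and $w=2+O(\eps)$. With the variable $\ell=Hs$, we get
$$q=6\int_0^{1-\eta}(1-\ell)^2\,d\ell+O(\eps)=2-2\eta^3+O(\eps).$$
The claim follows since $\eps=o(\eta^3)$. In Case II, $q\leq CHs_*=C\sqrt H$ tends to $0$, whereas $w$ has a positive lower bound.

Adding (\ref{rest}) and the inequalities of Proposition \ref{piece}, we obtain
$$\gamma\int_\Omega f\,dv\leq\sum_{i=1}^k\gamma\int_{\widehat U_i}f\,dv+\gamma\int_Rf\,dv<\int_\Sigma fw\,dA .$$
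The last inequality is strict by Proposition \ref{piece} if $k\geq1$, and because $\Sigma'=\Sigma$ if $k=0$. This contradicts Proposition \ref{mink}, and both theorems are proved.\pfend

\section{Rotational tori}

We return to the examples of \cite{LM}, with $\kappa=4$. For $H>0$ and $b\in(0,1)$, let $t_1<t_2$ be the roots of $P(t)=t(1-t)-H^2(t-b)^2$. By \cite[Section 3]{LM}, these data define a rotational surface of mean curvature $H$, whose profile curve advances at each oscillation by the angle
$$\Theta(H,b)=\frac1\tau\int_{t_1}^{t_2}\frac{H(t-b)}{\sqrt{P(t)}}\,\frac{\sqrt{1-t+\tau^2t}}{\sqrt t\,(1-t)}\,dt .$$
Their tori come from the zeros of $\Theta$. Liu and Ma ask whether such tori also exist when $\kappa\leq8\tau^2$. They do not.

\begin{thm}\label{thm3}
If $\kappa\leq8\tau^2$, then $\Theta(H,b)>0$ for all $H>0$ and $b\in(0,1)$.
\end{thm}

\pf We make the change of variable
$$u=\frac t{1-t}=\frac b{1-b}\,e^{2s} .$$
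Then $H(t-b)/\sqrt{t(1-t)}$ becomes the odd function $S(s)=2H\sqrt{b(1-b)}\,\sinh s$. If $S(s_0)=1$, we get
$$\Theta=\frac2\tau\int_{-s_0}^{s_0}\frac{S}{\sqrt{1-S^2}}\,\sqrt{G(u)}\,ds,\qquad G(u)=\frac{u(1+\tau^2u)}{(1+u)^2}.$$
We have $G'(u)=\big(1+(2\tau^2-1)u\big)/(1+u)^3$, which is positive because $2\tau^2\geq1$. So the contribution of each $s>0$ exceeds, in absolute value, that of $-s$.\pfend

\begin{rem}
Proposition \ref{propX} and Theorems \ref{thm2} and \ref{thm3} make it natural to ask whether the conclusion of Theorem \ref{thm1} holds in the whole range $\kappa\leq8\tau^2$. Our proof does not reach this range, because the inequality $q<w$ in Case I requires $\eps$ to be small.
\end{rem}

\end{document}
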